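\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{Moments of twisted $L$-functions to almost all prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the mean square, over prime moduli $q$, of the error term in the fourth moment of Dirichlet $L$-functions. We do the same for the second moment of the twists of any two Hecke eigenforms of level one. In every case the asymptotic formula holds with error $O(q^{-1/3+\eps})$ for almost all primes. The main tool is a large sieve inequality for Kloosterman sums with varying modulus. The results are unconditional, and the exponent suffers no loss from possible exceptional eigenvalues.
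\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Error terms in moments of twists}
Our starting point is the work of Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c \cite{BFKMM} on the moments
\[
M_{f,g}(q)=\frac1{q-2}\sum_{\substack{\chi\bmod q\\ \chi\ \mathrm{primitive}}}L(f\otimes\chi,\tfrac12)\overline{L(g\otimes\chi,\tfrac12)},
\]
where $q$ is an odd prime and $f,g$ are fixed Hecke eigenforms of level one. Each form may be a holomorphic cusp form, a Maa{\ss} cusp form, or the Eisenstein series $E$ with eigenvalues $\lambda_E(n)=d(n)$. Thus $M_4(q)=M_{E,E}(q)$ is the average of $|L(\chi,\frac12)|^4$. Young \cite{Yo} proved that
\begin{equation}\label{young}
M_4(q)=P_4(\log q)+O(q^{-\eta+\eps})
\end{equation}
with $\eta=5/512$ and an explicit polynomial $P_4$ of degree four.

In \cite{BFKMM} this was raised to $\eta=1/32$. Analogous formulas were given there with $\eta=1/68$ for $M_{f,E}$ and with $\eta=1/144$ for two cusp forms, the latter under a hypothesis since removed by Kowalski, Michel and Sawin \cite{KMS}. The best exponents in the literature are now $1/20$ for $M_4$ \cite{BFKMM2}, $1/22$ for $M_{f,E}$ with $f$ holomorphic \cite{KZ}, and $1/90$ for two cusp forms \cite{BP}. On the Ramanujan--Petersson conjecture, Wu \cite{Wu} reaches $1/14$ in \eqref{young}. The expected exponent is $1/2$ \cite{CFKRS}.

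Our first result gives the exponent $1/3$ in mean square.

\begin{theorem}\label{thm1}
For $Q\ge3$ and $\eps>0$, we have
\[
\sum_{\substack{2<q\le Q\\ q\ \mathrm{prime}}}|M_4(q)-P_4(\log q)|^2\ll_\eps Q^{1/3+\eps}.
\]
In particular,
\[
M_4(q)=P_4(\log q)+O(q^{-1/3+\eps})
\]
for all but $O_\eps(Q^{1-\eps})$ primes $q\le Q$.
\end{theorem}

The second result shows that nothing is lost when cusp forms enter. The root number of $L(f\otimes\chi,s)L(g\otimes\overline\chi,s)$ is $\pm1$ and depends only on $f$, $g$ and $\chi(-1)$ \cite[Lemma 2.1]{BFKMM}. Let $\nu_{f,g}\in\{0,1,2\}$ be the number of parities for which it equals $1$.

\begin{theorem}\label{thm2}
Let $f$ be cuspidal, and let $g$ be cuspidal or equal to $E$. Then
\[
\sum_{\substack{2<q\le Q\\ q\ \mathrm{prime}}}|M_{f,g}(q)-P_{f,g}(\log q)|^2\ll_{f,g,\eps}Q^{1/3+\eps}.
\]
If $f\ne g$, then $P_{f,g}$ is the constant $\nu_{f,g}L(f\otimes g,1)/\zeta(2)$, where $L(f\otimes E,s)=L(f,s)^2$. The polynomial $P_{f,f}$ has degree one and leading coefficient $2L(\mathrm{sym}^2f,1)/\zeta(2)$.
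\end{theorem}

\begin{remark}
(1) For $0<\eta<1/3$, the error exceeds $q^{-\eta}$ for at most $O(Q^{1/3+2\eta+\eps})$ primes $q\le Q$, in either theorem.

(2) The theorems fall short of the conjecture in two respects. We do not reach the exponent $1/2$, and we do not improve the exponent known for \emph{every} prime.

(3) Averages over the modulus are a standard device for higher moments \cite{CIS,CLMR}. There the error terms are summed with smooth weights and may cancel one another. A mean square bound amounts to allowing arbitrary weights.
\end{remark}

\subsection{Plan of the proof and a large sieve for Kloosterman sums}
Let $q\asymp Q$. As in \cite{Yo,BFKMM}, one has to evaluate sums of $\lambda_f(m)\lambda_g(n)$ over $m\equiv\pm n\pmod q$ with $m\asymp M$, $n\asymp N$ and $MN\le Q^{2+\eps}$. Suppose that $M\le N$.

\subsubsection*{The balanced range}
If $N/M\le Q^{2/3}$, we write $n\mp m=qr$ and apply Parseval's formula to the shifted convolution sums. This bounds the mean square by about $N/Q\le Q^{1/3+\eps}$.

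\subsubsection*{The unbalanced range}
Otherwise, Voronoi summation in $n$ produces a linear form in Kloosterman sums $S(k,1;q)$ of length $X=Q^2M/N\le Q^{4/3}$. For such forms we prove the following inequality.

\begin{theorem}\label{thm3}
For arbitrary complex numbers $a_k$,
\[
\sum_{Q<c\le2Q}\Bigl|\sum_{1\le k\le Q}a_kS(k,1;c)\Bigr|^2\ll_\eps Q^{7/3+\eps}\sum_k|a_k|^2 .
\]
\end{theorem}

Completing the sum over $k$ and estimating trivially gives $Q^{3+\eps}$ here. Instead, we transform the completed sum by reciprocity. The result is a multiplicative convolution to a new modulus $h$, whose eigenvalues are Kloosterman sums twisted by characters. Poisson summation with the moduli inside the square is used in the work of Luo \cite{Lu}, and the emergence of Kloosterman sums to a third modulus is familiar from the ``beyond endoscopy'' computations of Venkatesh \cite{Ve} and Herman \cite{He}.

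\subsubsection*{Major arcs}
Possible exceptional eigenvalues prevent us from extending Theorem \ref{thm3} to $k\le Q^{4/3}$. We therefore split the dual sequence, indexed by the modulus, according to the support of its Fourier transform. On the minor arcs, Weil's bound allows the full length $Q^{4/3}$. Near fractions with denominator $L\le Q^{1/3}$, the Kuznetsov formula allows the length $QL$. When $X$ exceeds $QL$, the denominators are so small that the original sum can be treated directly.

Section \ref{sec2} contains background material. The balanced and unbalanced ranges occupy Sections \ref{sec3} and \ref{sec4}, and Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{sec5}.

\subsection{Notation}
We fix a small $\eps>0$, take $Q$ large, and put $\Delta=Q^\eps$. Implied constants may depend on $f,g,\eps$. We write $Y\lle Z$ if $Y\ll\Delta^CZ$ for an absolute constant $C$, and $q\sim Q$ if $Q<q\le2Q$. A quantity is \emph{negligible} if it is $O_A(Q^{-A})$ for every $A$. A \emph{test function} is a smooth function $W$ supported in $[1/2,2]$ with $W^{(j)}\ll_j\Delta^j$.

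As usual $e(x)=e^{2\pi ix}$, a star restricts a sum to invertible classes, and
\[
S(m,n;c)=\sums_{x\bmod c}e\Bigl(\frac{mx+n\bar x}c\Bigr),\qquad r_c(n)=S(n,0;c),\qquad |r_c(n)|\le(c,n).
\]
We put $\cL_c(x)=\log x+2\gamma_0-2\log c$, where $\gamma_0$ is Euler's constant. For functions on $\Rr$ we write $\widehat W(\xi)=\int W(x)e(-x\xi)\,dx$. For sequences we write $\widehat\beta(\theta)=\sum_n\beta_ne(n\theta)$, and $\|\beta\|$ is the $\ell^2$-norm.

\section{Automorphic and arithmetic background}\label{sec2}

\subsection{Hecke eigenvalues and Voronoi summation}
By \cite{KS} and Rankin--Selberg theory,
\begin{equation}\label{RS}
|\lambda_f(n)|\le d(n)n^{7/64},\qquad\sum_{n\le x}|\lambda_f(n)|^2\ll x^{1+\eps}.
\end{equation}
For cuspidal $f$ we have Wilton's bound (\cite[Theorem 5.3]{Iw1}, \cite[Theorem 8.1]{Iw2}), uniformly in $\theta\in\Rr$:
\begin{equation}\label{wilton}
\sum_{n\le x}\lambda_f(n)e(n\theta)\ll x^{1/2+\eps}.
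\end{equation}

\begin{lemma}\label{voronoi}
Let $W$ be supported in $[1/2,2]$ with $W^{(j)}\ll_jP^j$, where $P\ge1$. For $(a,c)=1$,
\[
\sum_n\lambda_g(n)W\Bigl(\frac nN\Bigr)e\Bigl(\frac{an}c\Bigr)=\frac{\delta_{g=E}}c\int\cL_c(x)W\Bigl(\frac xN\Bigr)dx+\frac Nc\sum_\pm\sum_{v\ge1}\lambda_g(v)e\Bigl(\mp\frac{\bar av}c\Bigr)\widetilde W_\pm\Bigl(\frac{vN}{c^2}\Bigr),
\]
where $\widetilde W_\pm$ depends only on $W$ and $g$, and
\[
(y\partial_y)^j\widetilde W_\pm(y)\ll_{j,A}P^j(1+|\log y|)(1+y/P^2)^{-A}.
\]
\end{lemma}

See \cite[Lemmas 2.3 and 2.4]{BFKMM}. Here $\widetilde W_\pm(y)$ is the integral of $W(x)$ against a Bessel function of $4\pi\sqrt{xy}$, so $y\partial_y$ can be moved onto $W$. The singularity at $0$ is at worst logarithmic, because spectral parameters are real in level one. For a test function $W$ and $y\ge Q^{-3}$, Mellin inversion gives, up to a negligible error,
\begin{equation}\label{mellin}
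\widetilde W_\pm(y)=\int_{|t|\le\Delta^2}\omega_\pm(t)y^{-\eps-it}\,dt,\qquad\omega_\pm(t)\lle1 .
\end{equation}

\subsection{Twisted Kloosterman sums}
For a character $\psi$ modulo $\ell$ and a positive multiple $h$ of $\ell$, put
\[
S_\psi(h)=\sums_{x\bmod h}\psi(x)e\Bigl(\frac{x+\bar x}h\Bigr),\qquad\rho(\ell)=\prod_{p^k\|\ell,\ k\ge2}p^{k/2-1}\le\ell^{1/2}.
\]
Weil's bound can fail for these sums at prime powers \cite[\S9]{KL}. The following averaged version suffices.

\begin{lemma}\label{weil}
For $H\ge1$,
\[
\sum_{h\le H,\ \ell\mid h}\frac{|S_\psi(h)|}h\ll H^\eps\Bigl(\frac{H^{1/2}}\ell+\frac{\rho(\ell)}{\ell^{1/2}}\Bigr).
\]
\end{lemma}

\begin{proof}
The sum $S_\psi(h)$ is the product over $p^k\|h$ of
\[
K_p=\sums_{x\bmod p^k}\psi_p(x)e\Bigl(\frac{t(x+\bar x)}{p^k}\Bigr),\qquad t\equiv\overline{h/p^k}\pmod{p^k},
\]
where $\psi_p$ is the $p$-component of $\psi$. If $k=1$, then $|K_p|\le2p^{1/2}$ by Weil.

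Let $k\ge2$ and $i=\lfloor k/2\rfloor$. Define $a$ by $\psi_p(1+p^{k-i}z)=e(az/p^i)$, and put $D=a^2+4t^2$. Replacing $x$ by $x(1+p^{k-i}z)$ and averaging over $z$ restricts the sum to
\[
tx^2+ax-t\equiv0\pmod{p^i}.
\]
There are at most two roots modulo $p$, so $|K_p|\le2p^{k-1}$. For finer bounds we distinguish three cases.
\begin{itemize}
\item If $p=2$, then $16\nmid D$. There are $O(1)$ roots modulo $2^i$, and $K_2\ll2^{k/2}$.
\item If $p$ is odd and divides $D$, there are at most $2(D,p^i)^{1/2}$ roots. Hence $|K_p|\le2p^{k/2}(D,p^i)$.
\item If $p\nmid2D$, there are at most two roots, and each contributes $p^{k/2}$ in absolute value. For odd $k$ this uses a quadratic Gauss sum modulo $p$ \cite[Lemma 12.3]{IK}. Its leading coefficient is $t(x+\bar x)/2$, whose square is $D/4\not\equiv0$.
\end{itemize}

If $p^k\nmid\ell$, then $p\mid a$, and the second case cannot occur. Otherwise write $h=\ell n$. Then $a$ depends only on $\psi$ and $p$, and $(D,p^i)=((a\ell p^{-k}n)^2+4,p^i)$. Let $\ell'$ be the odd part of $\ell$. By the Chinese remainder theorem there is an integer $a_0$, depending only on $\psi$, such that
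\[
S_\psi(\ell n)\ll(\ell n)^{1/2+\eps}\min\bigl\{(a_0^2n^2+4,\ell'),\rho(\ell)\bigr\}.
\]
For odd $j$, the congruence $a_0^2n^2+4\equiv0\pmod j$ has at most $d(j)$ solutions. The sum of the minimum over $n\le Z$ is therefore $O(\ell^\eps(Z+\rho(\ell)))$, and partial summation finishes the proof.
\end{proof}

\begin{lemma}\label{kuz}
Let $\psi$ be even. Let $F$ be smooth on $[1/2,\infty)$, zero beyond $H\ge1$, and satisfy $x^jF^{(j)}(x)\ll_j1$. Then
\[
\sum_{\ell\mid h}\frac{S_\psi(h)}hF(h)\ll H^\eps\Bigl(1+\frac H{\ell^2}\Bigr)^{7/32}.
\]
\end{lemma}

\begin{proof}
This is Iwaniec's density argument \cite[Chapter 11]{Iw2}. By a partition of unity we may assume that $F$ is supported on $x\asymp H$. By Lemma \ref{weil} we may also assume that $H\ge H_0=C\ell^2$, with $C$ a large constant.

Apply the Kuznetsov formula for $\Gamma_0(\ell)$ with nebentypus $\psi$, with both frequencies equal to $1$ and with $\phi(x)=F(4\pi/x)$ \cite[Lemma 4.5]{Dr}. At a real spectral parameter or weight $t$, the Bessel transforms of $\phi$ are $O((1+|t|)^{-3}\log H)$ \cite[Lemma 4.4]{Dr}. By the spectral large sieve \cite[\S4.2]{Dr}, the regular spectrum with $|t|\le T$ has total weight $O(T^2)$ for $T\geq 1$, uniformly in $\ell$ and $\psi$. Hence
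\[
\sum_{\ell\mid h}\frac{S_\psi(h)}hF(h)=\sum_j\mu_j\int_0^\infty\frac{J_{-2\nu_j}(x)-J_{2\nu_j}(x)}{\sin\pi\nu_j}\,\phi(x)\frac{dx}x+O(\log H).
\]
Here $\frac14-\nu_j^2$ runs over the exceptional eigenvalues, so $0<\nu_j\le7/64$ by \cite{KS}. The weights $\mu_j\ge0$ do not depend on $F$.

For small $x$, the power series shows that the kernel is $\gg x^{-2\nu_j}$ and $\ll x^{-2\nu_j}\log(1/x)$, uniformly in $\nu_j$. Taking for $F$ a non-negative bump function at $H_0$ and using Lemma \ref{weil}, we obtain $\sum_j\mu_jH_0^{2\nu_j}\ll\ell^\eps$. Therefore $\sum_j\mu_jH^{2\nu_j}\ll\ell^\eps(H/H_0)^{7/32}$, which proves the lemma.
\end{proof}

Below we only need the exponent $1/3$ in place of $7/32$.

\section{Shifted convolution sums in mean square}\label{sec3}

\subsection{Statement of the result}
Let $W_1,W_2$ be test functions, let $1\le M,N\le Q^3$, and put $W(x,y)=W_1(x/M)W_2(y/N)$. For $h\ne0$ define
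\begin{align*}
D^\pm(h)&=\sum_{n\mp m=h}\lambda_f(m)\lambda_g(n)W(m,n),\\
D_0^\pm(h)&=\delta_{f=g=E}\sum_{c\ge1}\frac{r_c(h)}{c^2}\int_{y\mp x=h}\cL_c(x)\cL_c(y)W(x,y)\,dx .
\end{align*}
The sums occurring in the moment, and their main terms, are
\begin{align*}
B^\pm(q;M,N)&=\frac1{\sqrt{MN}}\Bigl(\sum_{r\ne0}D^\pm(qr)-\frac1q\sum_{m,n}\lambda_f(m)\lambda_g(n)W(m,n)\Bigr),\\
B_0^\pm(q;M,N)&=\frac1{\sqrt{MN}}\Bigl(\sum_{r\ne0}D_0^\pm(qr)-\frac{\delta_{f=g=E}}q\iint\cL_1(x)\cL_1(y)W(x,y)\,dx\,dy\Bigr).
\end{align*}

\begin{theorem}\label{balanced}
We have
\[
\sum_{q\sim Q}|B^\pm(q;M,N)-B_0^\pm(q;M,N)|^2\lle\frac{M+N}Q .
\]
\end{theorem}

By \eqref{wilton} and Dirichlet's estimate in the divisor problem, the two terms carrying the factor $1/q$ contribute $\lle(M+N)^{1/2}/Q$ to the difference. This is sufficient. In the other terms $|r|\ll(M+N)/Q$. By Cauchy's inequality and the divisor bound, it remains to prove
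\begin{equation}\label{variance}
\sum_{h\ne0}|D^\pm(h)-D_0^\pm(h)|^2\lle MN .
\end{equation}

\subsection{The case of at least one cusp form}
The number $D^\pm(h)$ is the $h$-th Fourier coefficient of $S_1S_2$, where
\[
S_1(\theta)=\sum_m\lambda_f(m)W_1(m/M)e(\mp m\theta),\qquad S_2(\theta)=\sum_n\lambda_g(n)W_2(n/N)e(n\theta).
\]
Bound a cuspidal factor pointwise by \eqref{wilton}, and the other factor in $L^2$ by \eqref{RS}. Parseval's formula then gives \eqref{variance}.

\subsection{The case \texorpdfstring{$f=g=E$}{f=g=E}}
By symmetry we may assume $M\le N$. We use a finite expansion of $d(n)$ in Ramanujan sums, as in \cite[\S5]{Yo}. Fix a smooth $\phi$ equal to $1$ on $(0,1/2]$ with $\phi(t)+\phi(1/t)=1$. Then
\[
d(n)=2\sum_{a\mid n}\phi\Bigl(\frac{a^2}n\Bigr)=\sum_{c\ge1}\frac{r_c(n)}c\Phi\Bigl(\frac{c^2}n\Bigr),\qquad\Phi(z)=2\sum_{j\ge1}\frac{\phi(j^2z)}j .
\]
We have $\Phi(z)=0$ for $z\ge2$ and $z^j\Phi^{(j)}(z)\ll_j1+|\log z|$. The Mellin transform of $\phi$ is $1/s+O(s)$ near $0$, so a contour shift gives
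\begin{equation}\label{Phi}
\Phi(c^2/x)=\cL_c(x)+O(c/\sqrt x).
\end{equation}

By Poisson summation, $S_1(\theta)=\sum_{a/c}I_{1,c}(\theta-a/c)$. The sum is over all reduced fractions with $c\le2\sqrt M$, and
\[
I_{1,c}(\xi)=\frac1c\int\Phi\Bigl(\frac{c^2}x\Bigr)W_1\Bigl(\frac xM\Bigr)e(\mp\xi x)\,dx\lle\frac Mc\Bigl(1+\frac{M|\xi|}\Delta\Bigr)^{-A}.
\]
These fractions are $1/(4M)$-spaced, so for each $\theta$ only $\lle1$ terms are not negligible. The same holds for $S_2(\theta)=\sum_{a'/c'}I_{2,c'}(\theta-a'/c')$, with $N$ in place of $M$.

Consider first the terms of $S_1S_2$ with $a/c\ne a'/c'$. Only those with $|a/c-a'/c'|\le2\Delta^2/M$ matter. For given $c,c'$ there are $\lle cc'/M$ such pairs up to integer translation. The squared $L^2$-norm of this part is thus
\[
\lle\sum_{c\le2\sqrt M}\ \sum_{c'\le2\sqrt N}\frac{M^2}{c^2}\cdot\frac N{c'^2}\cdot\frac{cc'}M\lle MN .
\]
The terms with $a/c=a'/c'$ have $h$-th Fourier coefficient
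\[
\sum_c\frac{r_c(h)}{c^2}\int_{y\mp x=h}\Phi\Bigl(\frac{c^2}x\Bigr)\Phi\Bigl(\frac{c^2}y\Bigr)W(x,y)\,dx .
\]
By \eqref{Phi}, this differs from $D_0^\pm(h)$ by
\[
\ll M\sum_c\frac{(c,h)}{c^2}\min\Bigl(1,\frac c{\sqrt M}\Bigr)\log^2(cQ)\lle\sqrt M .
\]
Only $O(N)$ values of $h$ occur, and \eqref{variance} follows.\qed

\section{Kloosterman sums with varying modulus}\label{sec4}

\subsection{Statements of the results}
The aim of this section is the following bound.

\begin{theorem}\label{unbalanced}
If $MN\le\Delta Q^2$ and $N\ge\frac14Q^{2/3}M$, then
\[
\sum_{\substack{q\sim Q\\ q\ \mathrm{prime}}}|B^\pm(q;M,N)|^2\lle Q^{1/3}.
\]
\end{theorem}

Within this section $q$ need not be prime unless we say so. Let $L_0$ be the power of $2$ in $[Q^{1/3},2Q^{1/3})$. For $L=1,2,4,\dots,L_0/2$, let $\fA_L\subset\Rr/\Zz$ be the set of points within $\Delta^3/Q$ of a reduced fraction $a/\ell$ with $L\le\ell<2L$. These arcs are disjoint. Let $\fA_{L_0}$ be the rest of the circle.

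We say that $\beta\in\ell^2(\Zz)$ has \emph{type} $L$ if $\widehat\beta$ vanishes outside $\fA_L$. Every sequence is an orthogonal sum of $O(\log Q)$ sequences, one of each type. To $\beta$ we attach the finite sequence
\[
b_q=w(q/Q)\beta_q ,
\]
where $w$ is any smooth function supported in $[1/2,4]$ with $w^{(j)}\ll_j\Delta^{2j}$.

\begin{proposition}\label{sieve}
If $\beta$ has type $L$ and $X\lle QL$, then
\[
\sum_{d\ge1}d^2\sum_{|k|\le X/d^2}\Bigl|\sum_{c\ge1}b_{cd}S(k,1;c)\Bigr|^2\lle Q^{7/3}\|\beta\|^2 .
\]
\end{proposition}

Theorem \ref{thm3} follows by duality: take $X=Q$ and $w=1$ on $[1,2]$, keep the term $d=1$, and sum over the types. We shall use the proposition in the following form.

\begin{corollary}\label{bilinear}
Let $\beta$ have type $L$. Let $\gamma(d,m,v)$ be supported on integers with $d,|m|,v\ge1$ and $d^2|m|v\lle QL$. Then
\[
\sum_{d,m,v}d\,\gamma(d,m,v)\sum_cb_{cd}S(m,v;c)\lle Q^{7/6}\|\beta\|\,\|\gamma\| .
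\]
\end{corollary}

\begin{proof}
Insert the Selberg--Kuznetsov identity $S(m,v;c)=\sum_{j\mid(m,v,c)}jS(mv/j^2,1;c/j)$, and put $d'=dj$ and $k=mv/j^2$. The sum becomes
\[
\sum_{d',k}d'\gamma'(d',k)\sum_cb_{cd'}S(k,1;c),
\]
where $d'^2|k|\lle QL$. The divisor bound gives $\|\gamma'\|\lle\|\gamma\|$. Now apply Cauchy's inequality and Proposition \ref{sieve}.
\end{proof}

\subsection{A reciprocity identity}
Fix an even Schwartz function $\Omega\ge0$ such that $\Omega\ge1$ on $[-1,1]$ and $\widehat\Omega$ is supported in $[-1,1]$. The sum over $d$ in Proposition \ref{sieve} removes a coprimality condition from the next formula.

\begin{lemma}\label{identity}
For $X>0$ and any finitely supported sequence $(b_q)_{q\ge1}$,
\[
\frac1X\sum_{d\ge1}d^2\sum_{k\in\Zz}\Omega\Bigl(\frac{kd^2}X\Bigr)\Bigl|\sum_cb_{cd}S(k,1;c)\Bigr|^2=\widehat\Omega(0)\sum_qq|b_q|^2+\mathcal R,
\]
where
\[
\mathcal R=\sum_{h\ne0}\ \sums_{z\bmod h}\ \sum_{\substack{q,q'\\ q'\equiv zq\bmod h}}b_q\overline{b_{q'}}\;e\Bigl(\frac1h\Bigl(\frac q{q'}+\frac{q'}q-z-\bar z\Bigr)\Bigr)\widehat\Omega\Bigl(\frac{Xh}{qq'}\Bigr).
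\]
\end{lemma}

\begin{proof}
Expand the square and apply Poisson summation in $k$. The left side becomes
\[
\sum_{d}\ \sum_{x/c,\ x'/c'}b_{cd}\overline{b_{c'd}}\;e\Bigl(\frac{\bar x}c-\frac{\overline{x'}}{c'}\Bigr)\widehat\Omega\Bigl(\frac{Xh}{cc'd^2}\Bigr),\qquad h=xc'-x'c .
\]
The inner sum is over pairs of reduced fractions, up to simultaneous integer translation. The terms with $h=0$ give the diagonal, since $\sum_{c\mid q}\varphi(c)=q$.

Let $h\ne0$. Complete the columns $(x,c)$ and $(x',c')$ to matrices in $\mathrm{SL}_2(\Zz)$, and write
\[
\begin{pmatrix}x'&*\\c'&y'\end{pmatrix}=\begin{pmatrix}x&*\\c&y\end{pmatrix}\begin{pmatrix}z&*\\h&\bar z\end{pmatrix}.
\]
Then $c'=zc+hy$ and $c=\bar zc'-hy'$. Consequently
\[
\frac{\bar x}c-\frac{\overline{x'}}{c'}\equiv\frac yc-\frac{y'}{c'}=\frac1h\Bigl(\frac c{c'}+\frac{c'}c-z-\bar z\Bigr)\pmod1 .
\]
The invertible class $z\bmod h$ does not depend on the completions. It satisfies
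\[
c'\equiv zc\pmod h,\qquad\bigl(c,(c'-zc)/h\bigr)=1 .
\]
Conversely, such a $z$ determines the row $(c,y)$, and hence the pair of fractions up to translation.

Finally put $q=cd$ and $q'=c'd$. Each triple $(q,q',z)$ with $q'\equiv zq\pmod h$ arises from exactly one $d$, namely $d=(q,(q'-zq)/h)$.
\end{proof}

\subsection{Proof of Proposition \ref{sieve}}
By positivity we may assume that $X=\Delta^CQL$ with $C\ge4$. Apply Lemma \ref{identity}, in which now $|h|\le H:=16Q^2/X$. The diagonal is $O(Q\|\beta\|^2)$ and $L\ll Q^{1/3}$, so it suffices to show that
\begin{equation}\label{goalR}
\mathcal R\lle Q^{4/3}L^{-1}\|\beta\|^2 .
\end{equation}

For $\psi\bmod\ell$ put $G_\psi(q)=\sum_{a\bmod\ell}\overline\psi(a)e(aq/\ell)$. For $h\ge1$ and $(z,h)=1$ we have
\[
\delta_{q'\equiv zq\bmod h}=\frac1h\sum_{\ell\mid h}\ \sums_{a\bmod\ell}e\Bigl(\frac{a(zq-q')}\ell\Bigr)=\frac1h\sum_{\ell\mid h}\frac1{\varphi(\ell)}\sum_{\psi\bmod\ell}\psi(z)G_\psi(q)\overline{G_\psi(q')} .
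\]
Summing over $z$ and combining $h$ with $-h$, we obtain
\[
\mathcal R=\sum_{\ell\le H}\frac1{\varphi(\ell)}\sum_{\psi\bmod\ell}\ \sum_{q,q'}\beta_qG_\psi(q)\overline{\beta_{q'}G_\psi(q')}\,\mathcal K_\psi\Bigl(\frac qQ,\frac{q'}Q\Bigr),
\]
where, with $\tau=u/u'+u'/u$,
\[
\mathcal K_\psi(u,u')=w(u)\overline{w(u')}\sum_{h\ge1,\ \ell\mid h}\frac{S_\psi(h)}h\Bigl(e\Bigl(-\frac\tau h\Bigr)+\psi(-1)e\Bigl(\frac\tau h\Bigr)\Bigr)\widehat\Omega\Bigl(\frac{Xh}{Q^2uu'}\Bigr).
\]
The weight attached to $S_\psi(h)/h$ satisfies the hypotheses on $F$ in Lemma \ref{kuz}, and so do its derivatives in $u,u'$. For odd $\psi$ all these weights are $O(1/h)$, so the sum is trivially $\lle1$. Hence Lemmas \ref{weil} and \ref{kuz} show that the derivatives of $\mathcal K_\psi$ of order $j$ are $\ll_j\Delta^{2j+1}\fS(\ell)$, where
\[
\fS(\ell)=\min\Bigl\{\Bigl(1+\frac H{\ell^2}\Bigr)^{1/3},\ \frac{H^{1/2}}\ell+\frac{\rho(\ell)}{\ell^{1/2}}\Bigr\}.
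\]

Write $\mathcal K_\psi(u,u')=\iint\kappa_\psi(t,t')e(tu-t'u')\,dt\,dt'$. Then $\kappa_\psi\lle\fS(\ell)$, and the range $\max(|t|,|t'|)>\Delta^3$ is negligible. The sum over $q,q'$ becomes $\iint\kappa_\psi(t,t')T_\psi(t)\overline{T_\psi(t')}\,dt\,dt'$, with
\[
T_\psi(t)=\sum_{a\bmod\ell}\overline\psi(a)\widehat\beta\Bigl(\frac a\ell+\frac tQ\Bigr).
\]
We use $|T_\psi(t)T_\psi(t')|\le|T_\psi(t)|^2+|T_\psi(t')|^2$ and sum over $\psi$ by orthogonality. This gives
\begin{equation}\label{multiplier}
\mathcal R\lle Q\int_{\fA_L}|\widehat\beta(\theta)|^2(1+\mathfrak m(\theta))\,d\theta,\qquad\mathfrak m(\theta)=\sum_{\substack{a/\ell\ \mathrm{reduced},\ \ell\le H\\|\theta-a/\ell|\le\Delta^3/Q}}\fS(\ell).
\end{equation}

Suppose that $L<L_0$, and let $\theta$ lie in the arc around $a_0/\ell_0$. Any other fraction with denominator at most $H$ has distance at least $1/(2LH)=\Delta^C/(32Q)$ from $a_0/\ell_0$, so it does not occur in $\mathfrak m(\theta)$. Since $H\le Q/L$, we get
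\[
\mathfrak m(\theta)\le\fS(\ell_0)\le(1+Q/L^3)^{1/3}\ll Q^{1/3}/L .
\]

Suppose that $L=L_0$. Then only denominators $Q^{1/3}\le\ell\le H\le Q^{2/3}$ occur. Consider those with $R\le\ell<2R$. If $u$ is the squarefull part of $\ell$, then $\rho(\ell)=u^{1/2}/\rad(u)$. Moreover, the fractions with $u\mid\ell$ are $u/(4R^2)$-spaced. These denominators therefore contribute
\[
\lle\frac{Q^{1/3}}R\Bigl(1+\frac{R^2}Q\Bigr)+\frac1{R^{1/2}}\sum_{u<2R}\frac{u^{1/2}}{\rad(u)}\Bigl(1+\frac{R^2}{uQ}\Bigr)\lle1
\]
to $\mathfrak m(\theta)$, because $Q^{1/3}\le R\le Q^{2/3}$ and $\sum_{u\le x}1/\rad(u)\ll x^\eps$.

In both cases \eqref{multiplier} implies \eqref{goalR}.\qed

\subsection{Proof of Theorem \ref{unbalanced} for cuspidal \texorpdfstring{$g$}{g}}
We begin with remarks valid for any $g$. Put $N^*=Q^2/N$. The hypotheses give
\begin{equation}\label{sizes}
M\ll\Delta^{1/2}Q^{2/3},\qquad MN^*\ll Q^{4/3}.
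\end{equation}
To absorb the sign in $B^\pm$, put $\alpha_{\pm m}=\lambda_f(m)W_1(m/M)$ for $m\ge1$, and let $\alpha$ vanish elsewhere. Then $\|\alpha\|^2\lle M$. We write $W$ for $W_2$. The condition $r\ne0$ is automatic, because $N/M$ is large.

Fix $w$ with $w=1$ on $[1,2]$. Let $\cF$ be a function on the integers in $[Q/2,4Q]$, and suppose that
\begin{equation}\label{dual}
\sum_qb_q\cF(q)\lle Q^{1/6}\|\beta\|
\end{equation}
for every $L$ and every $\beta$ of type $L$. Decomposing the sequence $\delta_{q\sim Q}\overline{\cF(q)}$ into types, we deduce that $\sum_{q\sim Q}|\cF(q)|^2\lle Q^{1/3}$.

Now let $g$ be cuspidal. The term with $1/q$ in $B^\pm$ is negligible, by Lemma \ref{voronoi} with $c=1$. So we must prove \eqref{dual} for
\begin{equation}\label{F1}
\cF(q)=\frac1{\sqrt{MN}}\sum_{n\equiv m\bmod q}\alpha_m\lambda_g(n)W\Bigl(\frac nN\Bigr).
\end{equation}
Detecting the congruence by additive characters and applying Lemma \ref{voronoi}, we also have
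\begin{equation}\label{F2}
\cF(q)=\frac{(Q/q)^2}{Q\sqrt{MN^*}}\sum_\pm\sum_{cd=q}d\sum_{m,v}\alpha_m\lambda_g(v)\widetilde W_\pm\Bigl(\frac{vd^2N}{q^2}\Bigr)S(\pm m,v;c).
\end{equation}

\subsubsection*{The case $L=L_0$ or $N^*\le\Delta^8L^2$}
Here $MN^*\lle QL$ by \eqref{sizes}. In \eqref{F2} we discard the negligible terms with $vd^2>\Delta^3N^*$ and separate variables by \eqref{mellin}. The resulting power of $q/Q$ is absorbed into $w$. Corollary \ref{bilinear} then applies with $\|\gamma\|^2\lle\sum_dMN^*/d^2\ll MN^*$, and gives \eqref{dual}.

\subsubsection*{The case $L<L_0$ and $N^*>\Delta^8L^2$}
By Fourier inversion,
\begin{equation}\label{inversion}
\beta_q=\frac1Q\sum_{L\le\ell<2L}\ \sums_{a\bmod\ell}e\Bigl(-\frac{aq}\ell\Bigr)\int_{|t|\le\Delta^3}\widehat\beta\Bigl(\frac a\ell+\frac tQ\Bigr)e\Bigl(-\frac{tq}Q\Bigr)dt .
\end{equation}
Insert this and \eqref{F1} in \eqref{dual}, and eliminate $q$ by writing $n=m+qr$. Then $r\asymp N/Q$. For fixed $\ell,a,t,m,r$, the coefficient $\lambda_g(n)$ is multiplied by a function of period $\ell r$ and by the weight
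\[
W\Bigl(\frac nN\Bigr)w\Bigl(\frac{n-m}{rQ}\Bigr)e\Bigl(-t\,\frac{n-m}{rQ}\Bigr).
\]
As a function of $n/N$, this weight satisfies the hypotheses of Lemma \ref{voronoi} with $P=\Delta^3$. Expand the periodic function in additive characters and apply that lemma. Every modulus $c\mid\ell r$ satisfies $N/c^2\gg N^*/L^2>\Delta^8$. Hence the dual sums are negligible, and \eqref{dual} holds.\qed

\subsection{Proof of Theorem \ref{unbalanced} for \texorpdfstring{$g=E$}{g=E}}
Let $q$ be prime for the moment. The trivial additive character cancels the term with $1/q$ in $B^\pm$, and we apply Lemma \ref{voronoi} to the other characters. Since $r_q(m)=-1$, the polar term contributes $\lle\sqrt{MN}/Q^2\lle1/Q$. What remains is the part of \eqref{F2} with $d=1$.

Open the divisor function by writing $v=v_1v_2$, and localize $v_i\asymp N_i$ by smooth dyadic partitions of unity. We may assume that $N_2\le N_1$ and $N_1N_2\le\Delta^3N^*$. Then $v_2<q$, so $S(\pm m,v_1v_2;q)=S(\pm mv_2,v_1;q)$. By \eqref{mellin} and Minkowski's inequality, it suffices to bound the mean square of
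\[
\cF(q)=\frac1{Q\sqrt{MN^*}}\sum_{0<|k|\le K}\gamma_k\sum_vU\Bigl(\frac v{N_1}\Bigr)S(k,v;q).
\]
Here $K=4MN_2$ and $\|\gamma\|^2\lle K$, and $U$ is supported in $[1/2,2]$ with $U^{(j)}\ll_j\Delta^{2j}$. By \eqref{sizes},
\begin{equation}\label{Ksize}
KN_1\lle MN^*\ll Q^{4/3},\qquad K\ll(M\cdot MN_1N_2)^{1/2}\ll\Delta^2Q .
\end{equation}
The formula defines $\cF(q)$ for all integers $q$, and we prove \eqref{dual} for it.

If $L=L_0$ or $N_1\le\Delta^8L$, then $KN_1\lle QL$, and \eqref{dual} follows from Corollary \ref{bilinear}. So suppose that $L<L_0$ and $N_1>\Delta^8L$. Poisson summation and reciprocity give
\[
\sum_vU\Bigl(\frac v{N_1}\Bigr)S(k,v;q)=N_1\sum_{(n,q)=1}\widehat U\Bigl(\frac{nN_1}q\Bigr)e\Bigl(\frac{k\bar q}n\Bigr)e\Bigl(-\frac k{nq}\Bigr).
\]
We may restrict to $0<|n|\le Y:=\Delta^3Q/N_1$. We treat $n>0$; negative $n$ only changes the sign of $k$ in what follows.

Insert \eqref{inversion} and sum over $q$ first. The summand is the product of
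\[
\delta_{(q,n)=1}\,e\Bigl(-\frac{aq}\ell+\frac{k\bar q}n\Bigr)
\]
and a smooth function of $q/Q$, whose $j$-th derivative is $\ll_j\Delta^{3j}$ by \eqref{Ksize}. The first factor has period $\ell n\le2Q\Delta^{-5}$, so by Poisson summation it may be replaced by its mean value. This mean value is $S(-an/\ell,k;n)/n$ if $\ell\mid n$, and zero otherwise. Up to a negligible multiple of $\|\beta\|$, Cauchy's inequality now gives
\begin{equation}\label{almost}
\sum_qb_q\cF(q)\ll\frac{N_1}{Q\sqrt{MN^*}}\int_{|t|\le\Delta^3}\sum_{L\le\ell<2L}\Bigl(\,\sums_{a\bmod\ell}\Bigl|\widehat\beta\Bigl(\frac a\ell+\frac tQ\Bigr)\Bigr|^2\Bigr)^{1/2}\sum_{n\le Y,\ \ell\mid n}\frac{Z(\ell,n)}n\,dt,
\end{equation}
where
\[
Z(\ell,n)^2=\sup_{|\gamma'_k|=|\gamma_k|}\ \sum_{a\bmod\ell}\Bigl|\sum_k\gamma'_kS\Bigl(-\frac{an}\ell,k;n\Bigr)\Bigr|^2=\sup_{|\gamma'_k|=|\gamma_k|}\ \ell\sums_{z\bmod\ell}\Bigl|\sum_k\gamma'_k\sums_{\substack{x\bmod n\\x\equiv z\bmod\ell}}e\Bigl(\frac{kx}n\Bigr)\Bigr|^2 .
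\]
The supremum accounts for the factor $e(-k/(nq))$. By M\"obius inversion,
\[
\sums_{\substack{x\bmod n\\x\equiv z\bmod\ell}}e\Bigl(\frac{kx}n\Bigr)=\sum_{\substack{dj=n/\ell\\(d,\ell)=1,\ j\mid k}}\mu(d)\,j\,e\Bigl(\frac{(k/j)z\bar d}\ell\Bigr).
\]
Put $\Gamma_j^2=\sum_{j\mid k}|\gamma_k|^2$, so that $\sum_j\Gamma_j^2\lle K$. Orthogonality modulo $\ell$ gives
\[
Z(\ell,n)\ll\ell^{1/2}\sum_{j\mid n/\ell}j\,(\ell+K/j)^{1/2}\Gamma_j .
\]
Therefore
\[
\sum_{n\le Y,\ \ell\mid n}\frac{Z(\ell,n)}n\lle\ell^{-1/2}\sum_{j\le Y/\ell}(\ell+K/j)^{1/2}\Gamma_j\lle\ell^{-1/2}(Y+K)^{1/2}K^{1/2}.
\]
We substitute this in \eqref{almost} and apply Cauchy's inequality in $\ell$ and $t$. By \eqref{Ksize},
\[
\sum_qb_q\cF(q)\lle\frac{(N_1Y+N_1K)^{1/2}(N_1K)^{1/2}}{(QMN^*)^{1/2}}\|\beta\|\lle\Bigl(1+\frac{MN^*}Q\Bigr)^{1/2}\|\beta\|\ll Q^{1/6}\|\beta\| .
\]
This is \eqref{dual}, and Theorem \ref{unbalanced} is proved.\qed

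\section{Evaluation of the moments}\label{sec5}

It suffices to prove Theorems \ref{thm1} and \ref{thm2} for primes $q\sim Q$, with polynomials that do not depend on $Q$. Call a function of $q$ \emph{acceptable} if the sum of its squared absolute values over these primes is $\lle Q^{1/3}$. Anything of size $\lle Q^{-1/3}$ is acceptable.

\subsection{First reductions}
We follow \cite[\S6.1]{BFKMM}. Characters of a parity $\sigma$ with root number $-1$ contribute nothing, as one sees by pairing $\chi$ with $\overline\chi$. For the other parities, the approximate functional equation and orthogonality give the contribution
\[
\frac{q-1}{q-2}\sum_{(mn,q)=1}\frac{\lambda_f(m)\lambda_g(n)}{\sqrt{mn}}V_\sigma\Bigl(\frac{mn}{q^2}\Bigr)\Bigl(\delta_{m\equiv n\bmod q}+\sigma\delta_{m\equiv-n\bmod q}-\frac{1+\sigma}{q-1}\Bigr).
\]
Here $V_\sigma(x)=\frac1{2\pi i}\int_{(2)}\mathcal G_\sigma(s)x^{-s}\,ds/s$. The quotient of gamma factors $\mathcal G_\sigma$ is holomorphic for $\Re s>-1/2$, decays exponentially in vertical strips, and satisfies $\mathcal G_\sigma(0)=1$. In particular $x^jV_\sigma^{(j)}(x)\ll_{j,A}(1+x)^{-A}$.

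By \eqref{RS}, the contribution equals $B^+(q)+\sigma B^-(q)+O(q^{-3/4})$, where
\[
B^\pm(q)=\sum_{m,n\ge1}\frac{\lambda_f(m)\lambda_g(n)}{\sqrt{mn}}V_\sigma\Bigl(\frac{mn}{q^2}\Bigr)\Bigl(\delta_{m\equiv\pm n\bmod q}-\frac1q\Bigr).
\]
The solutions $m=n$ of the congruence in $B^+(q)$ give, after a contour shift,
\begin{equation}\label{diagonal}
\operatorname*{res}_{s=0}\ \mathcal G_\sigma(s)\frac{L(f\otimes g,1+2s)}{\zeta(2+4s)}\frac{q^{2s}}s+O(q^{-1/2+\eps}).
\end{equation}
The residue is a polynomial in $\log q$. Unless $f=g=E$, its sum over the contributing parities is the polynomial $P_{f,g}$ of Theorem \ref{thm2}.

\subsection{The error terms}
Fix a smooth $W_0$ supported in $[1/2,2]$ with $\sum_{j\in\Zz}W_0(2^{-j}x)=1$ for $x>0$. In the rest of $B^\pm(q)$, insert
\[
1=\sum_{M,N}\ \sum_{j\in\Zz}W_0\Bigl(\frac mM\Bigr)W_0\Bigl(\frac nN\Bigr)W_0\Bigl(\frac n{2^jm}\Bigr),
\]
where $M,N\ge1$ are powers of $2$. The terms with $MN>\Delta Q^2$ are negligible, and $2^{j-3}\le N/M\le2^{j+3}$. So $O(\log^2Q)$ pieces remain.

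Apply Mellin inversion to $V_\sigma$ on $\Re s=\eps$ and to the last factor on $\Re s=0$, truncating both integrals at height $\Delta$. Each piece becomes an integral of sums $B^\pm(q;M,N)$, with test functions independent of $q$, against a weight of size $\lle1$. By Minkowski's inequality, Theorems \ref{balanced} and \ref{unbalanced} apply to the pieces.

Let $J=\lceil\frac23\log_2Q\rceil$. The pieces with $|j|>J$ are acceptable by Theorem \ref{unbalanced}, where $f$ and $g$ are exchanged if $j<0$. If $|j|\le J$, then $M,N\lle Q^{4/3}$. By Theorem \ref{balanced} we may then replace $B^\pm(q;M,N)$ by $B_0^\pm(q;M,N)$ with an acceptable error. The latter vanishes unless $f=g=E$, and Theorem \ref{thm2} follows.\qed

\subsection{The main term for \texorpdfstring{$f=g=E$}{f=g=E}}
We need not compute the remaining main term. It is enough to show that it is a polynomial in $\log q$, up to an acceptable error.

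Undo the Mellin inversions in the terms $B_0^\pm$ and sum over $M,N$. The dyadic weights add up to $1$ on $x,y\ge1$. In $D_0^\pm(qr)$ we have $x,y\gg Q^{1/3}$, since $|j|\le J$. In the double integral, the region $\min(x,y)<1$ contributes $\lle Q^{-2/3}$.

Next replace $r_c(qr)$ by $r_c(r)$. This affects only the terms with $q\mid c$, and costs $\lle1/Q$ for each $r$. Only $|r|\lle Q^{1/3}$ matters, so the total cost is $\lle Q^{-2/3}$.

After the substitution $(x,y)\mapsto(qx,qy)$, we are left with $\sum_{|j|\le J}\mathcal O_j(\log q)$, where
\begin{align*}
\mathcal O_j(\xi)&=\sum_{c\ge1}\frac1{c^2}\sum_{r\ne0}r_c(r)I_{c,j}(r)-\int_\Rr I_{1,j}(r)\,dr,\\
I_{c,j}(r)&=\int_{\substack{y\mp x=r\\x,y>0}}(\xi+\cL_c(x))(\xi+\cL_c(y))V_\sigma(xy)W_0\Bigl(\frac y{2^jx}\Bigr)\frac{dx}{\sqrt{xy}} .
\end{align*}
The sums and integrals converge absolutely. Each $\mathcal O_j$ is a polynomial of degree at most $2$, independent of $q$ and $Q$. We claim that, with $T=2^{|j|/2}$,
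\begin{equation}\label{tail}
\mathcal O_j(\xi)\ll(1+|\xi|)^2T^{-1+\eps}.
\end{equation}

It suffices to prove this for $|j|\ge2$ and $|\xi|\le1$. Put $(x,y)=|r|(x_1,y_1)$. Then $x_1$ runs over an interval of length $O(T^{-2})$, on which $x_1y_1\asymp T^{-2}$. Hence, for real $r\ne0$,
\[
|I_{c,j}(r)|+|rI_{c,j}'(r)|\ll\frac1T\Bigl(1+\frac{|r|}T\Bigr)^{-2}\bigl(\log(cT)+\bigl|\log|r|\bigr|\bigr)^2 .
\]
For $c=1$, the sum and the integral therefore differ by $O(T^{-1+\eps})$. For $2\le c\le T^2$ we use partial summation with the bound $\sum_{1\le r\le R}r_c(r)\ll c\log c$. For $c>T^2$ we use $|r_c(r)|\le(c,r)$. Each of these two ranges contributes $O(T^{-1+\eps})$, which proves \eqref{tail}.

By \eqref{tail}, the series $\sum_{j\in\Zz}\mathcal O_j$ converges to a polynomial, and the terms with $|j|>J$ contribute $\lle Q^{-1/3}$ at $\xi=\log q$. Together with \eqref{diagonal}, this gives a polynomial $P$, independent of $Q$, such that $M_4(q)-P(\log q)$ is acceptable. In particular this difference tends to zero along an infinite sequence of primes. Comparison with Young's formula \eqref{young} shows that $P=P_4$, and Theorem \ref{thm1} is proved.\qed

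\end{document}
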